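\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{note}[theorem]{Note}
\newtheorem*{remark}{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathcal D}
\numberwithin{equation}{section}
\begin{document}
\title[Global solutions and pinch-off for Hele-Shaw bubbles]
{Two-phase Hele-Shaw bubbles: global solutions for fractal
near-circular shapes, and pinch-off in finite time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every viscosity ratio, we prove that a Reifenberg flat Hele-Shaw
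bubble close to a circle has a unique global evolution under surface
tension, and that it converges exponentially to a circle. The initial
curve may have infinite length. In particular, smallness of the tangent
angle in $BMO$ or $H^{1/2}$ is enough. We also show that smallness cannot
be dropped: if the fluid inside is viscous, some smooth bubble pinches
off in finite time. If one fluid is inviscid, the exponent $1/2$ is sharp.
\end{abstract}
\maketitle

\section{Introduction.}
A bubble in a Hele-Shaw cell that is driven only by surface tension
shortens its boundary at fixed area. One would like to know which shapes
relax to a circle, and whether some break up instead.

Constantin and Pugh \cite{CP} proved stability of the circle under analytic
perturbations in the one-phase problem. Ye and Tanveer \cite{YT} allowed
any viscosity ratio and a tangent angle perturbation small in $H^r$,
$r\ge4$. Gancedo, Garc\'ia-Ju\'arez, Patel and Strain \cite{G1,G2} added
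gravity, and in \cite{G2} reached the scale-invariant class of polar
graphs whose slope is small in the Wiener algebra. Such curves are $C^1$.
For an interface that is a graph and equal viscosities, Lazar \cite{La}
obtained global solutions with large slope, and Chen, Hu and Nguyen
\cite{CHN1} treated Lipschitz data small in $\dot B^1_{\infty,\infty}$.
With a viscosity jump, they prove local well-posedness for slopes with a
logarithmic modulus of continuity \cite{CHN2}. Agrawal and Patel
\cite{AP} constructed one-phase self-similar solutions from nearly flat
corners.

Breakup has been studied numerically and asymptotically
\cite{CD,Al,ABB}, mostly through the model $h_t+(h^nh_{xxx})_x=0$ with
$n=1$. For that model with a pressure forcing, Constantin, Elgindi, Nguyen
and Vicol \cite{CENV} proved pinch-off in finite or infinite time.
Finite-time rupture is known for $n<1/2$ \cite{BBD} and has recently been
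announced for $0<n<1$ \cite{Ru}. We know of no earlier proof of
finite-time pinch-off for the Hele-Shaw problem with surface tension.

Let $\Gamma$ be a smooth Jordan curve, oriented counterclockwise, with
interior $\Omega$, arclength $s$, length $L$, outer normal $\nu$ and
curvature $\kappa$. The viscosity $\mu$ equals $\mu_1\ge0$ outside and
$\mu_2\ge0$ inside. We normalize $\mu_1+\mu_2=1$ and put
$A=\mu_1-\mu_2\in[-1,1]$. The stream function $\psi$ is bounded,
continuous, and harmonic off $\Gamma$. Darcy's law and the pressure jump
$\kappa$ give, for all test functions $\varphi$,
\begin{equation*}
\D(\psi,\varphi):=\int_{\R^2}\mu\,\nabla\psi\cdot\nabla\varphi
=-\int_\Gamma\kappa\,d\varphi ,\tag{A.1}
\end{equation*}
and the curve moves with outward normal velocity
\begin{equation*}
V=\psi_s .\tag{A.2}
\end{equation*}
This is the problem of \cite{YT} with surface tension $\sigma=2$. Other
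values of $\sigma$ rescale time. It is invariant under
$(z,t)\mapsto(\lambda z,\lambda^3t)$.

\begin{note}
An argument of $\D$ given only on $\Gamma$ is extended harmonically to
both sides. We write $\mathcal H$ for the Hilbert transform,
$\Lambda=\mathcal H\partial$, and $[\,\cdot\,]_\beta$ for the H\"older
seminorm in the Euclidean distance.
\end{note}

\begin{definition}
A Jordan curve $\Gamma$, not necessarily rectifiable, is
\emph{$(\epsilon,R)$-flat} if for each $x\in\Gamma$ and $0<r\le R$ there
is a unit vector $e$ with the following property. A point $y\in B_r(x)$
lies in $\Omega$ if $(y-x)\cdot e<-\epsilon r$, and outside
$\overline\Omega$ if $(y-x)\cdot e>\epsilon r$. This is Reifenberg's
condition.
\end{definition}

\begin{definition}
A \emph{flat solution} with initial curve $\Gamma_0$ is a smooth family of
Jordan curves $\Gamma_t$, $t>0$, solving (A.1)--(A.2), such that
$\Gamma_t\to\Gamma_0$ in Hausdorff distance as $t\to0$, and such that for
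some $R'>0$ the curves are $(\epsilon_1,R')$-flat for all small $t$. Here
$\epsilon_1$ is the absolute constant of Proposition \ref{apriori}.
\end{definition}

Two observations drive the paper. First, on a flat curve the double layer
operator is small in a Euclidean H\"older norm, however long the curve is.
Second, a positive function of time with controlled second derivative must
vary slowly wherever it is small. Applied to the width of a neck, this
shows that solutions which stay smooth follow a linear equation, and that
equation does not preserve positivity.

Our main results are the following.

\begin{theorem}\label{main}
There is an absolute $\epsilon_0>0$ such that the following holds for all
$A\in[-1,1]$. Let $\Gamma_0$ be an $(\epsilon,R)$-flat Jordan curve with
$\epsilon\le\epsilon_0$, enclosing area $\mathcal S$.

{\rm(a)} There is a unique flat solution on $(0,T]$, where $T>0$ depends
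only on $R$ and a bound for the diameter. It encloses area $\mathcal S$,
and $|\partial_s^j\kappa|\le C_j\epsilon\, t^{-(j+1)/3}$ for all $j\ge0$.

{\rm(b)} There is $d=d(R)>0$ such that, if $\Gamma_0$ is within Hausdorff
distance $d$ of a unit circle, then the solution is global. It converges
to a circle of area $\mathcal S$, in every $C^k$, at the rate
$e^{-\lambda t}$ for every $\lambda<6(\pi/\mathcal S)^{3/2}$.
\end{theorem}

The number $6$ is the spectral gap at the unit circle. Flat curves may
have corners and spirals, and include von Koch curves of dimension
greater than one.

\begin{corollary}\label{cor}
There is an absolute $\epsilon>0$ such that the conclusions of Theorem
\ref{main} hold, up to a dilation, in each of the following cases.

{\rm(i)} $\Gamma_0$ is a closed curve with
$z_\alpha=e^{i\alpha+i\theta_0(\alpha)}$, where $\theta_0$ is
$2\pi$-periodic and $\|\theta_0\|_{BMO}<\epsilon$. This covers $\theta_0$
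small in $H^r$ for any $r\ge1/2$.

{\rm(ii)} $\Gamma_0$ is the image of a circle under a
$(1+\epsilon)$-quasiconformal map of the plane.
\end{corollary}

\begin{theorem}\label{sing}
{\rm(a)} Let $-1\le A<1$. There is a smooth Jordan curve, symmetric about
both axes, whose solution is smooth on a finite interval $[0,T^*)$ and
pinches off at $T^*$. More precisely, near the origin the bubble is
$\{|y|<h(x,t)\}$, and $h(\cdot,t)$ converges in $C^1$ as $t\to T^*$ to a
function between $x^2/2$ and $3x^2/2$.

{\rm(b)} Let $A=\pm1$ and $0\le r<1/2$. There are smooth Jordan curves of
length $2\pi$, with $\|\theta_0\|_{H^r}$ arbitrarily small, whose
solutions self-intersect in finite time.
\end{theorem}

So global existence for all smooth shapes fails at every viscosity ratio.
The theorem of \cite{YT}, as a statement for all $A\in[-1,1]$, holds
exactly for $r\ge1/2$. We do not decide whether $1/2$ is also the
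threshold for a fixed $|A|<1$, because the proof of Theorem \ref{sing}(a)
uses both symmetries. We do not treat gravity, and we make no claim that
the pinch-off is stable.

Several ideas are borrowed. Hershkovits \cite{He} started mean curvature
flow from Reifenberg sets, and our scheme of approximation and uniqueness
is modelled on his, although we have no comparison principle. The
treatment of Cauchy integrals by Whitney extension goes back to Kats
\cite{Ka}. Inequality \eqref{bernis} is a version, in the time variable,
of inequalities of Glaeser \cite{Gl} and Bernis \cite{Be}. The square
root map in the proof of Theorem \ref{sing}(b) is the device used in
\cite{CCFG} for splash singularities without surface tension.

In \S2 we give two reformulations, state the main estimates and deduce
Theorem \ref{sing}(a). Preliminary lemmas are in \S3. The estimate for
flat curves is proved in \S4 and the estimate for a neck in \S5. In \S6 we
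prove Theorem \ref{main}, Corollary \ref{cor} and Theorem \ref{sing}(b).
Two proofs are left to the appendix.

\section{Equivalent evolution equations}
\subsection{The vortex sheet.}
Write $\psi=-\frac1{2\pi}\int_\Gamma\log|\cdot-y|\,\gamma\,ds(y)$ with
$\int\gamma\,ds=0$, and let
\[
\mathcal C\gamma(s)=\frac1\pi\,PV\!\int
\frac{z_s(s)\,\gamma(s')}{z(s)-z(s')}\,ds' .
\]
By the jump relations, (A.1)--(A.2) become
\begin{equation*}
\gamma+A\Im\mathcal C\gamma=2\kappa_s,\qquad
V=-\tfrac12\Re\mathcal C\gamma .\tag{B.1}
\end{equation*}
Put $\gamma=\phi_s$. Up to a constant, $\phi$ is the jump of the harmonic
conjugate of $\psi$. The first equation integrates to
\begin{equation*}
\phi+AK\phi=2\kappa+\text{const},\qquad
K\phi(x)=-\frac1\pi\int_\Gamma\phi\,\partial_\nu\log|y-x|\,ds(y).\tag{B.2}
\end{equation*}
For any Lipschitz extension $\tilde\phi$ of $\phi$, Green's formula gives
\begin{equation}\label{green}
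K\phi(x)=-\phi(x)-\frac1\pi\int_\Omega
\nabla\tilde\phi(y)\cdot\nabla_y\log|y-x|\,dy .
\end{equation}

\begin{lemma}\label{smooth}
A smooth Jordan curve has a unique smooth solution on a maximal time
interval. On compact subintervals the solution depends continuously, in
$C^\infty$, on the curve and on $A$. The life span is bounded below in
terms of the length, the chord-arc constant and the $C^4$ norm of the
arclength parametrization. The area is constant, and
$dL/dt=-\D(\psi,\psi)$.
\end{lemma}
\begin{remark}
This is classical in nature; compare \cite{ES,YT}. The appendix gives a
proof, which we reuse for Theorem \ref{sing}(b).
\end{remark}

\subsection{A symmetric neck.}\label{neck}
Whenever we discuss necks, $\mu_2>0$ is fixed and constants may depend on
it. Take a smooth simple arc that begins as $y=x^2$, $0\le x\le1$,
continues in $\{x>1,\ y>0\}$, and ends on the $x$-axis, where reflection
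continues it smoothly. Choose a smooth area-preserving chart $P(x,w)$,
$0\le x\le b$, $|w|<c$, in which the arc is $w=0$. We require that
$P(x,w)=(x,x^2+w)$ for $x\le1$ and that $P$ respect the reflection at
$x=b$. Such a chart is obtained by moving along a transversal field and
parametrizing each line by area.

For a smooth function $w$ on $[0,b]$, even about both ends, put
\[
h=x^2+w,\quad \delta=w(0),\quad \omega=(\delta+x^2)^{1/2},\quad
\mathcal T=\{0<x<1,\ 0<y<h(x)\}.
\]

\begin{definition}
The class $\mathcal A$ consists of those $w$ with $\delta>0$,
$\|w\|_{H^2}\le c_0$, and $|h-\omega^2|\le\omega^2/2$ on $[0,1]$. Here
$c_0$ is a small fixed constant.
\end{definition}

For $w\in\mathcal A$, the arc $P(x,w(x))$ and its reflections in the axes
form a smooth Jordan curve. The flow preserves this symmetry, and $\psi$
is odd in both variables. The length of the arc is
\[
E(w)=\int_0^bF(x,w,w_x)\,dx,\qquad F(x,w,p)=|P_x+pP_w| .
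\]
We have $F_{pp}=F^{-3}$, and $F=(1+h_x^2)^{1/2}$ for $x\le1$.

Let $\varphi$ have mean zero on $[0,b]$, and let $\Phi=\int_0^x\varphi$.
Denote by $\psi_\varphi$ the bounded function on the first quadrant that
vanishes on the axes, equals $\Phi$ on the arc, and is harmonic elsewhere.
Put
\[
g(\varphi_1,\varphi_2)=\int_{\rm quadrant}
\mu\,\nabla\psi_{\varphi_1}\cdot\nabla\psi_{\varphi_2}.
\]
Here $\psi_{\varphi_2}$ may be replaced by any function of finite energy
with the same values on the arc and the axes.

Write $v=w_t$ and $\Psi=\int_0^xv$. Since $P$ preserves area,
$\psi=-\psi_v$. Thus (A.1)--(A.2) and their time derivative read
\begin{gather*}
g(v,\varphi)+E'(w)\varphi=0,\tag{C.1}\\
g(v_t,\varphi)+\dot g(v,\varphi)+E''(w)(v,\varphi)=0,\tag{C.2}
\end{gather*}
for all $\varphi\in H^1(0,b)$ of mean zero.

The limiting problem near the origin is linear. Let
$H=L^2((0,\infty),x^{-2}dx)$ and $\mathcal V=\{U\in H:U''\in L^2\}$. Let
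$\mathsf A=\mu_2^{-1}x^2\partial_x^4$ be the self-adjoint operator on $H$
defined by the closed form $\mu_2^{-1}\int (U'')^2$ on $\mathcal V$.

\begin{lemma}\label{linear}
There are $U_0\in C_c^\infty(0,\infty)$ and $\tau_0>0$ such that
$f(t)=(e^{-t\mathsf A}U_0)'(0)$ satisfies $f(0)=0$,
$\min_{[0,\tau_0]}f=-4$ and $f(\tau_0)\ge-1$.
\end{lemma}
\begin{proof}
For $U\in\mathcal V$ we have $U(0)=0$ and
$|U'(0)|\le|U(x)/x|+x^{1/2}\|U''\|_{L^2}$. Averaging over $(0,\lambda)$
and optimizing in $\lambda$ gives
$|U'(0)|^2\le C\|U\|_H\|U''\|_{L^2}$. So the functional
$U\mapsto(e^{-t\mathsf A}U)'(0)$ has norm at most $Ct^{-1/4}$ on $H$. It
is nonzero for small $t$, because $e^{-t\mathsf A}U\to U$ in $\mathcal V$
and $\mathcal V$ contains functions equal to $x$ near $0$. By density, it
is nonzero on some $U_0\in C_c^\infty(0,\infty)$. Then $f$ is continuous,
$f\not\equiv0$, $f(0)=0$, and $f\to0$ at infinity. Multiply $U_0$ by a
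suitable constant and take $\tau_0$ large.
\end{proof}

For small $\ell>0$ and $3\le a\le6$ we take the initial data
\begin{equation}\label{data}
w_0(x)=\ell^{5/2}\big(a+U_0'(x/\ell)\big).
\end{equation}
Let $\Pi$ be the path in the $(a,\tau)$-plane that runs straight from
$(6,0)$ to $(6,\tau_0)$ and then to $(3,\tau_0)$. On $\Pi$ we have
$a+f(\tau)\ge2$.

\subsection{Main results.}
\begin{definition}\label{reg}
A smooth Jordan curve is \emph{$(\eta,\rho)$-regular} if
$|\partial_s^j\kappa|\le\eta\rho^{-1-j}$ for $j=0,1,2$, and any two of its
points at distance less than $\rho$ are joined by a subarc of length at
most $2\rho$.
\end{definition}

\begin{prop}\label{apriori}
There are absolute constants $\epsilon_1,C,C_j$, and for each $D$ a time
$T_D>0$, with the following property. If $\Gamma_0$ is smooth,
$(\epsilon,4)$-flat with $\epsilon\le\epsilon_1$, and of diameter at most
$D$, then its solution exists on $[0,T_D]$. For $0<t\le T_D$ and
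$\rho=t^{1/3}$, the curve $\Gamma_t$ is $(C\epsilon,2)$-flat and
$(C\epsilon,\rho)$-regular, and
\begin{equation}\label{bounds}
\rho^{j+1}|\partial_s^j\kappa|+\rho^{j+2}|\partial_s^jV|
+\rho^2\|\nabla\psi\|_{L^\infty}\le C_j\epsilon\qquad(j\ge0).
\end{equation}
\end{prop}

\begin{prop}\label{energy}
There is $M$ such that the following holds for all small $\ell$. Let
$(a,\tau)\in\Pi$. Suppose that the solution with data \eqref{data} is
smooth on $[0,\tau\ell^2]$ and satisfies there
\begin{equation*}
\begin{gathered}
w\in\mathcal A,\qquad\delta\le\ell^2,\qquad
\delta(\tau\ell^2)\ge\ell^{5/2},\\
X^2:=\sup_t\|v\|_{H^1}^2+\int_0^{\tau\ell^2}
\big(g(v_t,v_t)+\|v\|_{H^2}^2\big)dt\le M^2 .
\end{gathered}\tag{H}
\end{equation*}
Then all the inequalities in {\rm(H)}, including those defining
$\mathcal A$, are strict, and
\begin{equation}\label{follow}
\big|\ell^{-5/2}\delta(\ell^2t)-a-f(t)\big|\le\tfrac12
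\qquad(0\le t\le\tau).
\end{equation}
Moreover, {\rm(H)} holds when $\tau=0$.
\end{prop}
\begin{remark}
These propositions are proved in \S4 and \S5, respectively.
\end{remark}

\begin{proof}[Proof of Theorem \ref{sing}(a)]
Fix a small $\ell$. Call $(a,\tau)\in\Pi$ good if the solution is smooth
on $[0,\tau\ell^2]$ and satisfies (H). The first point of $\Pi$ is good.
The good set is open, by Proposition \ref{energy} and Lemma \ref{smooth}.
The last point is not good, since \eqref{follow} would then make $\delta$
negative at some time.

Let $(a_*,\tau_*)$ be the first point that is not good. If its solution
were smooth on $[0,\tau_*\ell^2]$, then (H) would hold by continuous
dependence. So this solution has a finite life span
$T^*\le\tau_*\ell^2$. Again by continuous dependence, $w\in\mathcal A$ and
$\|v\|_{H^1}\le M$ on $[0,T^*)$. Hence $w(t)$ converges in $C^1$ as
$t\to T^*$ and stays bounded in $C^{3/2}$.

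If the limit of $\delta$ were positive, the curves would be
$(\epsilon_1,R)$-flat for a fixed $R$. Proposition \ref{apriori},
rescaled, would then continue the solution past $T^*$. So $\delta\to0$,
and the bounds on the limit of $h$ are those defining $\mathcal A$.
\end{proof}

\section{Preliminary lemmas}
\subsection{Flat curves.}
In this subsection $\Gamma$ is $(\epsilon_*,1)$-flat with diameter at most
$D$, where $\epsilon_*$ is a small absolute constant. Only constants
marked with $D$ depend on $D$.

\begin{lemma}\label{cover}
For $x\in\Gamma$ and $0<d\le r\le1$, the set $\Gamma\cap B_r(x)$ is
covered by $C(r/d)^{11/10}$ discs of radius $d$ centered on $\Gamma$.
Consequently
\begin{equation}\label{dist}
\int_{B_r(x)}\dist(y,\Gamma)^{-\beta}dy\le Cr^{2-\beta}
\qquad(0\le\beta\le\tfrac45,\ r\le\tfrac12).
\end{equation}
Also, $\Gamma=\mathsf F(\T)$ for a quasiconformal map $\mathsf F$ of the
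plane, whose dilatation, and H\"older exponent and seminorm on $\T$, are
controlled by $D$.
\end{lemma}
\begin{proof}
Fix $\lambda$ with $10/\lambda\le\lambda^{-11/10}$, and let
$\epsilon_*\le\lambda/4$. Since $\Gamma\cap B_r(x)$ lies in a strip of
width $2\epsilon_*r$, it is covered by $10/\lambda$ discs of radius
$\lambda r$ centered on $\Gamma$. Iteration gives the first claim. So
$\{\dist(\cdot,\Gamma)<d\}\cap B_r(x)$ has area at most
$Cr^2(d/r)^{9/10}$, which implies \eqref{dist}.

If $x,y\in\Gamma$ and $|x-y|\le1/2$, flatness gives a point of $\Gamma$
within $\frac35|x-y|$ of both. Repeated subdivision yields a path in
$\Gamma$ from $x$ to $y$ of diameter at most $C|x-y|$. Thus any two points
of $\Gamma$ are joined by a subarc of diameter at most $C_D|x-y|$. By
Ahlfors' theorem \cite{Ah}, a curve with this property is the image of
$\T$ under a quasiconformal map with dilatation controlled by $C_D$. Such
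maps are uniformly H\"older continuous \cite{LV}.
\end{proof}

\begin{lemma}\label{holder}
If $\Gamma$ is also smooth, the solution of {\rm(B.2)} satisfies
\[
[\phi]_{3/4}\le4[\kappa]_{3/4}+C_D[\kappa]_{2/3}.
\]
\end{lemma}
\begin{proof}
We first find $r_D>0$ such that
\begin{equation}\label{small}
|K\phi(x)-K\phi(x')|\le\tfrac14[\phi]_{3/4}\,r^{3/4}
\qquad\text{if }r=|x-x'|\le r_D .
\end{equation}
Normalize $[\phi]_{3/4}=1$ and $\phi(x)=0$. In \eqref{green} use the
Whitney extension \cite[Ch.~VI]{St}, for which $[\tilde\phi]_{3/4}\le C$
and $|\nabla\tilde\phi|\le C\dist(\cdot,\Gamma)^{-1/4}$. Put
$k(y)=\log|y-x|-\log|y-x'|$. For $|y-x|\ge2r$ we have
$|\nabla k|\le Cr|y-x|^{-2}$. By \eqref{dist}, the region
$|y-x|\ge\frac12$ contributes at most $C_Dr$ to the difference in
\eqref{small}, and the region $Nr\le|y-x|\le\frac12$ at most
$CN^{-1/4}r^{3/4}$. After rescaling to $r=1$, what remains is
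\[
I_N=\phi(x')-\phi(x)-\frac1\pi\int_{\Omega\cap B_N(x)}
\nabla\tilde\phi\cdot\nabla k .
\]

Fix $N$, and take any sequence of such configurations with
$\epsilon_*\to0$. Along a subsequence, $\Omega\cap B_N(x)$ tends to a
half-disc with $x,x'$ on its diameter. The extensions converge uniformly,
and by \eqref{dist} their gradients converge weakly in $L^3$. The kernels
$1_\Omega\nabla k$ converge strongly in $L^{3/2}$. So $I_N$ tends to the
same expression for the half-disc. There, Green's formula leaves only
$-\frac1\pi\int\tilde\phi\,\partial_\nu k$ over the semicircle, which is
$O(N^{-1/4})$. Choosing $N$, then $\epsilon_*$, then $r_D$, we obtain
\eqref{small}. With (B.2) it gives
\begin{equation}\label{abs}
[\phi]_{3/4}\le2[\kappa]_{3/4}+\tfrac14[\phi]_{3/4}+C_D\osc\phi .
\end{equation}

Quasiconformal maps change Dirichlet integrals by bounded factors. So the
Dirichlet integral of a harmonic function, on either side of $\Gamma$, is
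comparable to the squared $\dot H^{1/2}(\T)$ norm of its trace composed
with $\mathsf F$. Hence
$\|\nabla\psi\|_{L^2(\R^2)}^2\le C_D\D(\psi,\psi)$ for all $A$. Let
$\tilde\kappa$ be the Whitney extension of $\kappa$. By (A.1), Stokes'
theorem and \eqref{dist},
\[
\D(\psi,\psi)\le\|\nabla\tilde\kappa\|_{L^2(\Omega)}\|\nabla\psi\|_{L^2}
\le C_D[\kappa]_{2/3}\|\nabla\psi\|_{L^2}.
\]
Since $\phi$ is the jump of the conjugate of $\psi$, we get
$\|\phi\circ\mathsf F\|_{\dot H^{1/2}}\le C_D[\kappa]_{2/3}$. A H\"older
seminorm of $\phi\circ\mathsf F$ is bounded by $C_D[\phi]_{3/4}$. By
interpolation,
$\osc\phi\le\eta[\phi]_{3/4}+C_{\eta,D}[\kappa]_{2/3}$ for every $\eta>0$.
Insert this in \eqref{abs}.
\end{proof}

Fix a cutoff $\chi$ equal to $1$ on $[-4,4]$ and supported in $[-5,5]$,
and put $\chi_N=\chi(\cdot/N)$.

\begin{lemma}\label{local}
There are $c_N>0$, for $N\ge1$, and $\rho_D>0$ with the following
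property. Let $\Gamma$ be $(\epsilon,1)$-flat and $(\eta,\rho)$-regular,
with $\epsilon,\eta,\rho\le c_N$ and $\rho\le\rho_D$. Dilate so that
$\rho=1$, choose any origin of arclength, and normalize $\phi(0)=0$.

{\rm(i)} $\Gamma\cap B_{5N}(z(0))$ lies on the arc $|s|\le6N$, and on this
arc $|z_s(s)-z_s(0)|\le\frac1{100}$.

{\rm(ii)} For $|s|\le3N$ we have
$\mathcal C\gamma=\Lambda(\chi_N\phi)+\mathsf E$, where
$|\mathsf E|\le C\eta N^{-1/20}+C_N\eta^2$.

{\rm(iii)} $|\gamma|+|V|+|\nabla\psi|\le C\eta$. If
$\|\kappa\|_{C^\beta(\Gamma)}\le B\eta$ for a noninteger $\beta>1$, then
\[
\|\gamma-2\kappa_s\|_{C^\beta[-3,3]}
+\|V+\Lambda(\chi\kappa)\|_{C^\beta[-3,3]}\le C_{\beta,B}\,\eta .
\]
\end{lemma}
\begin{proof}
The arc $|s|\le10N$ is within $C\eta N^2$ of a segment. By flatness at
scale $20N$, every point of $\Gamma\cap B_{5N}(z(0))$ is within $1/2$ of
this arc. By regularity it lies on the arc. This gives (i).

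In the dilated units Lemma \ref{holder} reads
$[\phi]_{3/4}\le C\eta+C_D\rho^{1/12}\eta$, where $\rho$ is the original
scale. By Lemma \ref{cover}, the length of $\Gamma\cap B_r(z(0))$ is at
most $Cr^{11/10}$ for $1\le r\le1/\rho$, and the total length is at most
$C_D\rho^{-11/10}$. For small $\rho_D$ we therefore have
\begin{equation}\label{growth}
[\phi]_{3/4}\le C\eta,\qquad
\operatorname{length}(\Gamma\cap B_r(z(0)))\le Cr^{6/5}\quad(r\ge1).
\end{equation}
Split $\phi=\chi_N\phi+(1-\chi_N)\phi$ and integrate by parts in the
second piece. This gives
\[
\mathsf E(s)=\frac1\pi\int k(s,s')(\chi_N\phi)'(s')\,ds'
-\frac{z_s(s)}\pi\int\frac{(1-\chi_N)\phi\,dz(s')}{(z(s)-z(s'))^2},
\]
where $k(s,s')=\partial_s\log\int_0^1z_s(s'+\lambda(s-s'))\,d\lambda$.
Since $|\partial_{s'}k|\le C_N\eta$, the first term is $O(C_N\eta^2)$
after an integration by parts. By (i) and \eqref{growth}, the second is at
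most $C\eta\sum_{j\ge0}(2^jN)^{3/4-2+6/5}\le C\eta N^{-1/20}$. This proves
(ii).

Now take $N=1$. As $\Lambda(\chi\phi)$ is real, (B.1) gives
$\gamma=2\kappa_s-A\Im\mathsf E$. The origin was arbitrary, so
$|\gamma|\le C\eta$ everywhere. If $\kappa$ is bounded in $C^\beta$, so is
$k(\cdot,s')$. The second integral in $\mathsf E$ is a bounded holomorphic
function evaluated at $z(s)$. Hence
$\|\mathsf E\|_{C^\beta}\le C_{\beta,B}\eta$, which is the bound for
$\gamma-2\kappa_s$. Thus $\phi-2\kappa$ is $O(\eta)$ in
$C^{\beta+1}[-5,5]$, and the bound for $V$ follows. Regularity allows
$\beta=7/4$, so $V$ and both boundary values of $\nabla\psi$ are
$O(\eta)$. The maximum principle bounds $\nabla\psi$ everywhere.
\end{proof}

\subsection{Thin necks.}
We use the notation of \S\ref{neck}, and put
$\varphi^*(x)=\sup_{[0,x]}|\varphi|$.

\begin{lemma}\label{metric}
The following hold uniformly for $w\in\mathcal A$ and $\varphi$ of mean
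zero.

{\rm(a)} $c\int_0^b\Phi^2\omega^{-2}dx\le g(\varphi,\varphi)
\le C\|\varphi\|_{L^2}^2$.

{\rm(b)} $\int_{\mathcal T}\omega^{-k}|\nabla\psi_\varphi|^2
\le C\int_0^b\omega^{-k}(\varphi^*)^2dx$ for $0\le k\le4$.

{\rm(c)} Fix $\bar\Phi\in C_c^\infty[0,\infty)$ with $\bar\Phi(0)=0$, and
let $\varphi=\bar\Phi'(x/\ell)$, where $\ell$ is small and
$\delta\le\ell^2$. For any $v$ of mean zero, with primitive $\Psi$,
\[
\Big|g(v,\varphi)-\mu_2\int\frac{\Psi\Phi}{h}\,dx\Big|
\le C\ell\Big(\int_{|z|\le C\ell}\mu|\nabla\psi_v|^2\Big)^{1/2},
\]
where $C$ depends on $\bar\Phi$.
\end{lemma}
\begin{proof}
Away from the neck the geometry is uniformly Lipschitz, so the usual
trace, Poincar\'e and extension inequalities apply there. In the neck,
$\Phi^2\le h\int_0^h(\partial_y\psi_\varphi)^2dy$. This gives the lower
bound in (a). The extension $\psi^0=\Phi y/h$ satisfies
\begin{equation}\label{ext}
\int_0^h|\nabla\psi^0|^2dy\le C(\Phi^2\omega^{-2}+\omega^2\varphi^2),
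\end{equation}
and Hardy's inequality gives the upper bound.

For (b), the function $u=\psi_\varphi-\psi^0$ vanishes on $y=0$, $y=h$ and
$x=0$. Test $\Delta\psi_\varphi=0$ with $\zeta^2\omega^{-k}u$, where
$\zeta(x)$ cuts off to a small fixed interval $[0,c]$. We have
$\int u^2dy\le h^2\int u_y^2dy$ and
$h|\partial_x\omega^{-k/2}|\le C\omega\cdot\omega^{-k/2}$. So the terms in
which the derivative falls on the weight are absorbed when $c$ and $c_0$
are small. The terms containing $\psi^0$ are bounded by \eqref{ext}, whose
right side is at most $C(\varphi^*)^2$. The cutoff terms and the region
$x\ge c/2$ are bounded by (a).

For (c), extend $\Phi$ by $\psi^0$ inside. Then
$\int_0^h\partial_y\psi_v\,\partial_y\psi^0\,dy=\Psi\Phi/h$ exactly. On
the support of $\Phi$ we have $|h_x|\le C\ell^{1/2}$, so
\[
\int_{\mathcal T}(\partial_x\psi^0)^2
\le C\int(h\varphi^2+\Phi^2h_x^2/h)\,dx\le C\ell^2 .
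\]
Outside, extend $\Phi$ vertically with a cutoff at height $\ell$ above the
curve. This extension has Dirichlet integral $O(\ell^2)$.
\end{proof}

\begin{lemma}\label{prep}
For the data \eqref{data} we have $\|v(\cdot,0)\|_{H^1}\le C_0$, with
$C_0$ independent of $a$ and of small $\ell$. As $\ell\to0$,
$\ell^{-3/2}\Psi(\ell x,0)\to-\mathsf AU_0$ in $C^1_{loc}[0,\infty)$,
uniformly in $a$.
\end{lemma}
\begin{remark}
The proof is in the appendix.
\end{remark}

\section{Curvature estimate}
\begin{proof}[Proof of Proposition \ref{apriori}]
Say that $[0,t_*]$ is \emph{controlled by $\eta$} if, for $0<t\le t_*$,
the curve $\Gamma_t$ is $(\eta,t^{1/3})$-regular, $(\epsilon_*,1)$-flat,
and of diameter at most $D+1$. We assume that
$\epsilon_*,\eta,t_*^{1/3}\le c_1$ and $t_*^{1/3}\le\rho_{D+1}$, so that
Lemma \ref{local} applies.

\emph{Step 1: consequences of control.}
By Lemma \ref{local}(iii), $|V|\le C\eta t^{-2/3}$. So normal trajectories
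move by at most $C\eta t^{1/3}$ up to time $t$, and no point farther than
this from $\Gamma_0$ changes side. Hence $\Gamma_t$ is flat with constant
$C(\epsilon+\eta)$ at the scales $t^{1/3}/2\le r\le2$. At smaller scales
the same follows from regularity. Thus
\begin{equation}\label{stay}
\Gamma_t\text{ is }(C(\epsilon+\eta),2)\text{-flat}.
\end{equation}

We claim that \eqref{bounds} holds with $\eta$ in place of $\epsilon$.
Rescale the time in question to $1$ and work on $[\frac12,1]$. Measure
arclength from a point that moves normally. Then
\[
\kappa_t=-V_{ss}+(\mathsf T\kappa)_s,\qquad
\mathsf T=-\int_0^s\kappa V\,ds .
\]
Suppose that $\|\kappa\|_{C^\beta}\le C\eta$ on a time interval ending at
$1$. This is true for $\beta=7/4$. By Lemma \ref{local}(iii),
$V=-\Lambda(\chi\kappa)+\tilde{\mathsf E}$ on $[-3,3]$, with
$\|\tilde{\mathsf E}\|_{C^\beta}\le C\eta$. For a cutoff $\zeta$ supported
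in $[-2,2]$,
\[
(\partial_t+\Lambda^3)(\zeta\kappa)=[\Lambda^3,\zeta](\chi\kappa)
-\zeta\tilde{\mathsf E}_{ss}+\zeta(\mathsf T\kappa)_s .
\]
The commutator has order two, so the right side is $O(\eta)$ in
$B^{\beta-2}_{\infty,\infty}$. For $t\le1$, the operator $e^{-t\Lambda^3}$
maps this space to $C^{\beta+1/2}$ with norm $O(t^{-5/6})$. Duhamel's
formula gives $\|\kappa\|_{C^{\beta+1/2}}\le C\eta$ on a slightly shorter
time interval. Induction and Lemma \ref{local}(iii) prove the claim.

\emph{Step 2: improvement.}
There are absolute $\eta_0,t_0,M_0$ such that, if $[0,t_*]$ is controlled
by $\eta_0$ and $t_*\le t_0$, then it is controlled by $M_0\epsilon$.

Suppose not. Then there is a sequence of solutions, with $A$ and $D$
allowed to vary, for which $t_*\to0$ and the least controlling constants
satisfy $\eta_n\to0$ and $\epsilon_n/\eta_n\to0$. Each solution is smooth
at $t=0$, so one of the curvature bounds of Definition \ref{reg} is an
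equality at some point and some positive time. Rescale this time to $1$.
Put the point at the origin, with horizontal tangent and the interior
below.

By \eqref{stay}, Lemma \ref{local} applies with any fixed $N$ when $n$ is
large. By Step 1, on compact subsets of $\R\times(0,1]$ the curves are
graphs $y=\eta_nu_n(x,t)$, with all $x$-derivatives of $u_n$ and
$\partial_tu_n$ bounded. A subsequence converges to a function $u$ with
\[
|u_t|\le Ct^{-2/3},\qquad |u_{xx}|\le t^{-1/3},\qquad
\max_{j=2,3,4}|\partial_x^ju(0,1)|=1 .
\]
Divide Lemma \ref{local}(ii) by $\eta_n$, let $n\to\infty$, and then let
$N\to\infty$. The imaginary part shows that $\phi_n/\eta_n$ tends to
$-2u_{xx}$ up to a constant; by (iii) the convergence holds in
$C^2_{loc}$. The real part then gives $u_t=\Lambda u_{xx}$.

The limit $u_0=\lim_{t\to0}u$ exists, and $|u-u_0|\le Ct^{1/3}$. On each
fixed disc, the rescaled initial curves lie within
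$O(\epsilon_n)=o(\eta_n)$ of a line. So $u_0$ is affine. Thus $u-u_0$ is a
bounded solution of $(\partial_t+\Lambda^3)(u-u_0)=0$, and
\[
u(1)-u_0=e^{-(1-t)\Lambda^3}\big(u(t)-u_0\big).
\]
The kernel of $e^{-t\Lambda^3}$ has $L^1$ norm independent of $t$. Letting
$t\to0$ gives $u(1)=u_0$, a contradiction.

\emph{Step 3: continuation.}
Take $\epsilon_1$ so small that $M_0\epsilon_1<\eta_0/2$ and that the
constant in \eqref{stay}, for $\eta=M_0\epsilon_1$, is below
$\epsilon_*/4$. Short intervals are controlled by $\eta_0$, because
$\Gamma_0$ is smooth. On an interval controlled by $\eta_0$, Step 2,
\eqref{stay} and Lemma \ref{local}(i) improve every condition strictly.
Step 1 and Lemma \ref{smooth} continue the solution beyond the end of the
interval. So control persists up to a time $T_D$ that depends only on $D$.
\end{proof}

\section{Energy estimate}
\begin{proof}[Proof of Proposition \ref{energy}]
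Put $G=g(v_t,v_t)$ and $m=\|v\|_{C^1}$. Time integrals are over
$[0,\tau\ell^2]$. The constant $C$ is independent of $M$. The symbol
$o(1)$ refers to $\ell\to0$ with $M$ fixed, uniformly on $\Pi$. Since
$m^2\le C\|v\|_{H^1}\|v\|_{H^2}$,
\begin{equation}\label{m}
\int m^4dt\le C_M,\qquad\int m^jdt=o(1)\quad(0\le j\le3).
\end{equation}

\emph{Step 1: averages.}
Fix $\zeta\in C_c^\infty(0,1)$ with $\int\zeta=1$. Put
$\zeta_\lambda=\lambda^{-1}\zeta(\cdot/\lambda)$ and
$q_\lambda=\int v\zeta_\lambda\,dx$. Recall that $\dot\delta=v(0,t)$. For
$\sqrt\delta\le\lambda\le1$,
\begin{equation}\label{avg}
|q_\lambda-\dot\delta|+\lambda|\partial_\lambda q_\lambda|
\le C\min(\lambda m,\lambda^{1/2}M),\qquad
|\partial_tq_\lambda|\le C\lambda^{-1/2}G^{1/2}.
\end{equation}
The second bound follows from
$\partial_tq_\lambda=-\int\Psi_t\zeta_\lambda'$ and Lemma \ref{metric}(a).
By Lemma \ref{prep}, $|\dot\delta(0)|\le C\ell^{1/2}$. Taking
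$\lambda=\ell$ we obtain
\begin{equation}\label{size}
|\dot\delta|\le C_M\ell^{1/2},\qquad\delta\le C_M\ell^{5/2}.
\end{equation}

\emph{Step 2: use of positivity.}
Now take $\lambda=\delta^{2/5}$, $q=q_{\lambda(t)}(t)$, and
\[
I=q^4\delta^{-3/2},\qquad J=\delta^{1/10}(G+m^4).
\]
By \eqref{avg}, $|\dot\delta-q|\le C\lambda m$ and
$|\dot q|\le C\lambda^{-1/2}G^{1/2}+C\lambda m|\dot\delta|/\delta$. Note
that $\lambda^4\delta^{-3/2}=\delta^{1/2}\lambda^{-1}=\delta^{1/10}$.
Therefore
\begin{equation}\label{bernis}
\begin{aligned}
\frac d{dt}\big(q^3\delta^{-1/2}\big)
&=-\tfrac12q^3\dot\delta\,\delta^{-3/2}+3q^2\dot q\,\delta^{-1/2}\\
&\le-\tfrac12I+CI^{3/4}J^{1/4}+CI^{1/2}J^{1/2}\le-\tfrac14I+CJ .
\end{aligned}
\end{equation}
By \eqref{size}, $\int J\,dt\le C_M\ell^{1/4}$. At \emph{both} ends of the
time interval $\delta\ge\ell^{5/2}$ and $|q|\le C_M\ell^{1/2}$, so
$|q|^3\delta^{-1/2}\le C_M\ell^{1/4}$ there. Integrating \eqref{bernis}
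from $0$ to $t$ bounds $q^3\delta^{-1/2}$ from above. Integrating from $t$
to $\tau\ell^2$ bounds it from below. Integrating over the whole interval
bounds $\int I\,dt$. All three bounds are $C_M\ell^{1/4}$. Returning to
$\dot\delta$ by \eqref{avg}, we find for small $\ell$ that
\begin{equation}\label{glaeser}
|\dot\delta|\le\delta^{1/6},\qquad
\int\dot\delta^4\delta^{-3/2}dt\le C_M\ell^{1/4}.
\end{equation}

\emph{Step 3: the term $\dot g$.}
Choose a Lipschitz vector field $\xi$, tangent to the axes, that equals
$v(x)P_w$ on the arc. Take $\xi=(0,yv/h)$ in
$\mathcal T\cap\{x\le\frac12\}$. Elsewhere take $v(x)P_w$, cut off away
from the arc, and patch the two with a partition of unity. Pulling back
$g$ by the flow of $\xi$ gives
\[
\dot g(v,\varphi)=\int\mu\,
\big((\operatorname{div}\xi)\,\mathrm{Id}-\nabla\xi-\nabla\xi^{T}\big)
\nabla\psi_v\cdot\nabla\psi_\varphi .
\]
Hence
\begin{equation}\label{gdot}
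|\dot g(v,\varphi)|\le C\mathcal N^{1/2}g(\varphi,\varphi)^{1/2},\qquad
\mathcal N=\int\mu|\nabla\xi|^2|\nabla\psi_v|^2 .
\end{equation}
In $\mathcal T$ we have
$|\nabla\xi|\le C(|v|/h+|v_x|)\le C(|\dot\delta|\omega^{-2}+m\omega^{-1})$.
Elsewhere $|\nabla\xi|\le Cm$. Also
$v^*\le|\dot\delta|+\min(m\omega,M\omega^{1/2})$, so
$(v^*)^2\le2\dot\delta^2+2Mm\omega^{3/2}$. By Lemma \ref{metric}(a),(b),
\begin{align*}
\mathcal N&\le C\int_0^b(\dot\delta^2\omega^{-4}+m^2\omega^{-2})
(\dot\delta^2+Mm\omega^{3/2})\,dx\\
&\le C\big(\dot\delta^4\delta^{-3/2}+Mm\dot\delta^2\delta^{-3/4}
+m^2\dot\delta^2\delta^{-1/2}+Mm^3\big)\\
&\le C\big(\dot\delta^4\delta^{-3/2}+M^2m^2+\delta^{1/2}m^4+Mm^3\big).
\end{align*}
With \eqref{m} and \eqref{glaeser}, this gives
\begin{equation}\label{N}
\int\mathcal N\,dt=o(1).
\end{equation}

\emph{Step 4: the bound for $X$.}
Taking $\varphi=v_t$ in (C.2) gives
\[
G+\frac d{dt}E''(v,v)\le C\mathcal N+Cm\|v\|_{H^1}^2 .
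\]
We have $E''(v,v)\ge c\|v_x\|_{L^2}^2-C\|v\|_{L^2}^2$. By Lemma
\ref{metric}(a), $\|\Psi(t)-\Psi(0)\|_{L^2}\le C_M\ell$, so interpolation
with $H^2$ gives $\|v(t)-v(0)\|_{L^2}=o(1)$. Therefore
\[
\sup_t\|v\|_{H^1}^2+\int G\,dt\le CC_0^2+o(1).
\]
Next, (C.2), \eqref{gdot} and Lemma \ref{metric}(a) show that
$|E''(v,\varphi)|\le C(G+\mathcal N)^{1/2}\|\varphi\|_{L^2}$ for $\varphi$
of mean zero. Also $|E''(v,1)|\le C\|v\|_{H^1}$. This bounds
$(F_{pp}v_x+F_{pw}v)_x$ in $L^2$. The coefficients are bounded in $H^1$
and $m^2\le C\|v\|_{H^1}\|v\|_{H^2}$, so
\[
\|v\|_{H^2}^2\le C(G+\mathcal N+\|v\|_{H^1}^2).
\]
Thus $X^2\le CC_0^2+o(1)$, with $C$ independent of $M$. We fix
$M^2>2CC_0^2$ with $M>C_0$. This choice and \eqref{data} also give (H) for
$\tau=0$.

\emph{Step 5: the shape of the neck.}
Since $w=w_0+\int v\,dt$, we have $\|w\|_{H^2}\le C_M\ell<c_0$. Hence
\begin{equation}\label{wx}
|w_x|\le C_M\ell x^{1/2},\qquad|w-\delta|\le C_M\ell x^{3/2}.
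\end{equation}
So $h-\omega^2=w-\delta=o(1)\omega^2$ for $\ell\le x\le1$.

For $0<x_0\le\ell$, use (C.1) with
$\varphi=(x_0-x)_+-\frac12x_0^2\zeta_\ell$. This function has mean zero
and support in $[0,\ell]$, and $|\Phi|\le Cx_0^2$. We have
$\int2x\varphi_x\,dx=0$ and $h_x(1+h_x^2)^{-1/2}=h_x+O(|h_x|^3)$. So
\eqref{wx} gives
\[
E'(w)\varphi=-(w(x_0)-\delta)+O(C_M\ell^{1/2}x_0^2).
\]
By Lemma \ref{metric}(b) and \eqref{glaeser},
\[
\int_{\mathcal T}\omega^{-3/2}|\nabla\psi_v|^2
\le C\int_0^b\omega^{-3/2}(\dot\delta^2+M^2\omega)\,dx
\le C(\dot\delta^2\delta^{-1/4}+M^2)\le C_M .
\]
By \eqref{ext}, the extension $\psi^0=\Phi y/h$ satisfies
\[
\int_{\mathcal T}\omega^{3/2}|\nabla\psi^0|^2
\le C\int_0^\ell(x_0^4\omega^{-1/2}+\omega^{7/2}\varphi^2)\,dx
\le C\ell^{1/2}\omega(x_0)^4 .
\]
So the interior part of $g(v,\varphi)$ is at most
$C_M\ell^{1/4}\omega(x_0)^2$.

For the exterior part, reflect in the $y$-axis. Both $h$ and $\Psi$ are
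bounded in $C^{3/2}$, and $|\psi_v|\le\sup|\Psi|$. The boundary Schauder
estimate gives $|\nabla\psi_v|\le C_M$ on the outer side of the arc for
$x\le\frac12$. So the exterior part is at most
$C_M\|\Phi\|_{L^1}\le C_M\ell x_0^2$. Altogether
$|w(x_0)-\delta|\le C_M\ell^{1/4}\omega(x_0)^2$.

\emph{Step 6: the linear limit.}
Put $\bar\Psi(x,t)=\ell^{-3/2}\Psi(\ell x,\ell^2t)$ and
$\bar h=\ell^{-2}h(\ell x,\ell^2t)$. By (H), Lemma \ref{metric}(a) and
\eqref{size},
\[
\sup_t\int\bar\Psi_{xx}^2\,dx
+\iint\frac{\bar\Psi_t^2}{x^2+\delta\ell^{-2}}\,dx\,dt
+\sup_t|\bar\Psi_x(0,t)|^2\le C_M ,
\]
and $\bar\Psi(0,t)=0$. Take any sequence $\ell\to0$ along which $(a,\tau)$
converges, and extend $\bar\Psi$ as a constant in time after $\tau$. A
subsequence converges in $C^1_{loc}[0,\infty)$, uniformly in $t$, to a
function $Z$ with $Z_t\in L^2_tH$ and $Z_{xx}\in L^\infty_tL^2$. By Lemma
\ref{prep}, $Z(\cdot,0)=-\mathsf AU_0$. By Step 5, $\bar h\to x^2$ and
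$\bar h\ge\frac12(x^2+\delta\ell^{-2})$.

Insert $\varphi=\bar\Phi'(x/\ell)$ in (C.2) and multiply by $\ell^{1/2}$.
Use Lemma \ref{metric}(c) for the first term, and \eqref{gdot} with
$g(\varphi,\varphi)\le C\ell$ for the second. This gives
\[
\Big|\mu_2\int\frac{\bar\Psi_t\bar\Phi}{\bar h}\,dx
+\int\frac{\bar\Psi_{xx}\bar\Phi_{xx}}{(1+h_x^2)^{3/2}}\,dx\Big|
\le C\big(\ell^{3/2}G^{1/2}+\ell\,\mathcal N^{1/2}\big).
\]
In the rescaled time, the $L^2$ norm of the right side is at most
$C\ell^{1/2}M+C(\int\mathcal N\,dt)^{1/2}$, which is $o(1)$ by \eqref{N}.
Hence, up to the limit of $\tau$,
\[
\mu_2\int Z_t\bar\Phi\,x^{-2}dx+\int Z_{xx}\bar\Phi_{xx}\,dx=0 .
\]
The admissible $\bar\Phi$ are dense in $\mathcal V$, by truncation and
Hardy's inequality. The function $\partial_te^{-t\mathsf A}U_0$ solves the
same equation with the same initial value. Testing the equation for the
difference with the difference itself shows that
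$Z=\partial_te^{-t\mathsf A}U_0$. So
$\ell^{-1/2}\dot\delta(\ell^2t)=\bar\Psi_x(0,t)=f'(t)+o(1)$ uniformly,
and \eqref{follow} follows.

Finally, \eqref{follow} and $a+f(\tau)\ge2$ give
$\delta(\tau\ell^2)\ge\frac32\ell^{5/2}$. Together with \eqref{size} and
Steps 4 and 5, this makes every inequality in (H) strict.
\end{proof}

\section{Existence of solutions}
\begin{proof}[Proof of Theorem \ref{main}(a)]
\emph{Existence.}
Dilate so that $R=8$. Let $\Omega_0$ be the interior of $\Gamma_0$, and
let $u_r$ be the convolution of $1_{\Omega_0}$ with a radial mollifier
whose support is the disc of small radius $r$. For $x\in\Gamma_0$,
flatness shows that on $B_{9r}(x)$ the function $u_r$ differs from the
mollified indicator of a half-plane by $O(\epsilon)$, in the
scale-invariant $C^2$ norm. So in $B_{8r}(x)$ the set $\{u_r=\frac12\}$ is
a single smooth graph, with slope $O(\epsilon)$ and curvature
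$O(\epsilon/r)$, within $C\epsilon r$ of $\Gamma_0$. At distance more than
$r$ from $\Gamma_0$, $u_r$ is $0$ or $1$. These graphs overlap and
$\Gamma_0$ is connected, so the level set is a Jordan curve. It is
$(C\epsilon,4)$-flat: use the curvature bound at scales below $r$, and
closeness to $\Gamma_0$ at larger scales.

Apply Proposition \ref{apriori} to these curves and let $r\to0$. By
\eqref{bounds} and Lemma \ref{cover}, a subsequence of the solutions
converges smoothly on compact subintervals of $(0,T_D]$. The limit
satisfies \eqref{bounds}, is $(C\epsilon,2)$-flat, and is within
$C\epsilon t^{1/3}$ of $\Gamma_0$. It is a flat solution once
$C\epsilon_0\le\epsilon_1$. Its area is $\mathcal S$, because $\Gamma_0$
has measure zero by Lemma \ref{cover}.

\emph{Uniqueness.}
Let $\Gamma^1_t$ and $\Gamma^2_t$ be flat solutions with the same initial
curve. Write $\epsilon=\epsilon_1$, which we are free to decrease. After a
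dilation, apply Proposition \ref{apriori} from an initial time $t_0>0$ and
let $t_0\to0$. Its conclusions then hold for both solutions for small $t$,
with $\rho=t^{1/3}$. In particular, both curves are within $C\epsilon\rho$
of $\Gamma_0$, and their lengths are at most $C_D\rho^{-1/10}$. By Lemma
\ref{local}(i), $\Gamma^2_t$ is a normal graph $Y=z+w\nu$ over
$\Gamma^1_t$, with
\[
|w|/\rho+|w_s|+\rho|w_{ss}|\le C\epsilon .
\]
Geometric quantities without a superscript refer to $\Gamma^1_t$.

Put $W=w+\kappa w^2/2$. The integral $\int W\,ds$ is the difference of the
two areas. It is constant in time and is $O(\rho^{9/10})$, so it vanishes.
Define $\Psi$ on $\Gamma^1_t$ by $\Psi_s=W$, and put
\[
\mathcal E=\D(\Psi,\Psi),\qquad
Q^2=\|w_s\|_{L^2}^2+\rho^{-2}\|w\|_{L^2}^2 .
\]
Increments of $\Psi$ are signed areas bounded by the two curves and two
normal segments. Differentiate such an area along the normal trajectories
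of $\Gamma^1_t$, for which $\nu_t=-V_sz_s$. Up to a function of $t$,
\[
\Psi_t=\psi^2\circ Y-\psi^1-\tfrac12w^2V_s .
\]
Extend $V\nu$ to a vector field with gradient $O(\epsilon/t)$, and pull
back $\D$ by its flow. This gives
$\mathcal E'\le2\D(\Psi_t,\Psi)+C\epsilon\mathcal E/t$.

Extension into a tube of width $\rho$ shows that
\begin{equation}\label{tube}
\D(u,u)\le C(\rho\|u_s\|_{L^2}^2+\rho^{-1}\|u\|_{L^2}^2).
\end{equation}
So the term $w^2V_s$ contributes at most
$C\epsilon\rho^{-3/2}Q\mathcal E^{1/2}$ to $\mathcal E'$. In the same way,
extend $Y$ to a diffeomorphism $\tilde Y$ of the plane that is the
identity off this tube and satisfies
$\|\nabla\tilde Y-\mathrm{Id}\|_{L^2}\le C\rho^{1/2}Q$. Change variables
by $\tilde Y$ in (A.1) for $\Gamma_t^2$, and use
$|\nabla\psi^2|\le C\epsilon\rho^{-2}$. We get
\[
\D(\psi^2\circ Y-\psi^1,\Psi)=-\int(\kappa^2\circ Y-\kappa)W\,ds
+O(\epsilon\rho^{-3/2}Q\mathcal E^{1/2}),
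\]
where $\kappa^2$ denotes the curvature of $\Gamma^2_t$. We have
$\kappa^2\circ Y=(\kappa-\beta_s)/|Y_s|$, where
$\tan\beta=w_s/(1+\kappa w)$. Integration by parts gives
\begin{align*}
\int(\kappa^2\circ Y-\kappa)W\,ds
&=\int\beta\Big(\frac W{|Y_s|}\Big)_sds
+\int\kappa\Big(\frac1{|Y_s|}-1\Big)W\,ds\\
&\ge\|w_s\|_{L^2}^2-C\epsilon Q^2 .
\end{align*}

On an arc of length $\rho$,
$\|\Psi_s\|^2\le C(\rho^2\|\Psi_{ss}\|^2+\rho^{-2}\|\Psi-c\|^2)$ in $L^2$
for any constant $c$. Apply the trace inequality on the side where
$\mu\ge\frac12$, and sum over arcs. This yields
$Q^2\le C(\|w_s\|_{L^2}^2+\mathcal E/t)$. For small $\epsilon$ we conclude
that
\[
\mathcal E'\le C\epsilon\,\mathcal E/t .
\]
On the other hand, we may take $|\Psi|\le\rho L$. Then \eqref{tube} gives
$\mathcal E\le C(\rho^3L+\rho L^3)\le C_Dt^{7/30}$. If $C\epsilon<7/30$,
the nonincreasing function $t^{-C\epsilon}\mathcal E$ tends to $0$ as
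$t\to0$. So $\mathcal E=0$, and the solutions agree for small $t$. By
Lemma \ref{smooth} they agree afterwards.
\end{proof}

\begin{remark}
Flatness is necessary for estimates of this form. Suppose that $\Gamma_t$
tends to a Jordan curve $\Gamma_0$, is $(\eta,t^{1/3})$-regular, and has
$|V|\le\eta t^{-2/3}$ for $t\le T$. Comparing $\Gamma_0$ at scale $r$ with
$\Gamma_t$ at $t=(4r)^3$ shows that $\Gamma_0$ is
$(C\eta,T^{1/3}/4)$-flat.
\end{remark}

\begin{proof}[Proof of Theorem \ref{main}(b)]
Let $(\epsilon_0,R)$-flat curves tend to a unit circle in Hausdorff
distance, with $A$ allowed to vary. By the uniform estimates, a
subsequence of their solutions converges to a flat solution starting from
that circle. By uniqueness, the limit is stationary. This proves:

$(*)$ Given $R$ and $\eta$, there is $d>0$ such that an
$(\epsilon_0,R)$-flat curve within $d$ of a unit circle evolves into
curves that are $\eta$-close to that circle in $C^4$ for $T/2\le t\le T$.

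In particular $\mathcal S$ is close to $\pi$, and we may dilate so that
$\mathcal S=\pi$. Write a curve that is $C^4$-close to a unit circle as a
polar graph $1+u$ about its centroid. The modes $\hat u(0)$ and
$\hat u(\pm1)$ are quadratically small, and
$\int u=-\frac12\int u^2$. Also $\kappa=1-u-u''$ up to a term of
$H^{1/2}$ norm $O(\|u\|_{C^4}\|u\|_{H^{5/2}})$. By (A.1),
$\D(\psi,\psi)=\sup_\varphi(-2\int\kappa\,d\varphi-\D(\varphi,\varphi))$,
and we pull this back to the circle. With relative errors
$O(\|u\|_{C^4})$, we obtain
\begin{equation}\label{exp}
\begin{aligned}
L-2\pi&\simeq\pi\sum_{|k|\ge2}(k^2-1)|\hat u(k)|^2,\\
\D(\psi,\psi)&\simeq2\pi\sum_{|k|\ge2}|k|(k^2-1)^2|\hat u(k)|^2 .
\end{aligned}
\end{equation}

Fix a small $\eta$, and then $R'$ so that curves $\eta$-close to a unit
circle are $(\epsilon_0,R')$-flat. Let $d'$ and $T'$ be given by $(*)$ for
$R'$ and $\eta$. If $d$ is small, then $\Gamma_T$ is $\eta$-close to a
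unit circle and $L(T)-2\pi$ is as small as we please. The length
decreases. So by \eqref{exp}, any later curve that is $\eta$-close to a
unit circle is within $d'$ of one. We may therefore apply $(*)$ at the
times $T+jT'/2$, $j=0,1,\dots$. The solution is global, and by part (a)
all its $C^k$ norms stay bounded.

By \eqref{exp}, $\frac d{dt}(L-2\pi)\le-(12-C\|u\|_{C^4})(L-2\pi)$. So $u$
decays exponentially in $H^1$, and by interpolation in every $C^k$. Then
$\|u\|_{C^4}$ is integrable in time, whence $L-2\pi=O(e^{-12t})$.
Interpolating again gives every rate below $6$ in every $C^k$. The
centroid has speed $O(\|u\|_{C^4})$, so it converges at these rates too.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) Let $\theta_I$ be the mean of $\theta_0$ on an interval $I$ with
$|I|\le2\pi$. For $\alpha,\alpha'\in I$,
\[
\big|z(\alpha)-z(\alpha')+ie^{i\theta_I}(e^{i\alpha}-e^{i\alpha'})\big|
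\le\epsilon|I| .
\]
So $\Gamma_0$ is within $C\epsilon$ of a unit circle, and
$|z(\alpha)-z(\alpha')|\ge\frac12|\alpha-\alpha'|$ when
$|\alpha-\alpha'|\le\pi$. Hence $\Gamma_0$ is a Jordan curve, and
$\Gamma_0\cap B_r(z(\alpha))$ lies in $z([\alpha-4r,\alpha+4r])$. This arc
is within $C(\epsilon+r)r$ of a segment traversed at unit speed. Deforming
the arc to the segment shows that the winding number jumps by one across
the resulting strip. So $\Gamma_0$ is $(C(\epsilon+R),R)$-flat. Fix $R$
with $CR\le\epsilon_0/2$, and then take $\epsilon$ small.

(ii) Quasiconformal maps of the plane that fix $0$ and $1$ tend locally
uniformly to the identity as the dilatation tends to $1$ \cite{LV}. So for
small $\epsilon$ the given map is, on every disc, close to a similarity
relative to the size of the image. After a dilation, $\Gamma_0$ is then
$(\epsilon_0,R)$-flat for an absolute $R$, and within $d(R)$ of a unit
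circle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sing}(b)]
Take a smooth curve that agrees with the real axis outside a compact set
and bounds a mushroom of the inviscid fluid. Let the stem be pinched at
exactly one point, where two arcs touch with a quadratic gap. Map this
curve by $\zeta\mapsto e^{i\lambda\zeta}$, complete it along the unit
circle, and dilate it to length $2\pi$. Call the result $z_*$. After a
rotation, its angle $\theta$ is $O(1)$, with derivative $O(1/\lambda)$, on
an interval of length $O(\lambda)$. Elsewhere $\theta$ and $\theta_\alpha$
are $O(\lambda)$. By interpolation,
$\|\theta\|_{H^r}\le C\lambda^{1/2-r}$. Fix a small $\lambda$.

Choose a point $p_1$ in the cap and a point $p_2$ in the other component
of the inviscid region. Continue $\mathsf P(z)=\sqrt{(z-p_1)/(z-p_2)}$
along $z_*$. It takes opposite values at the two visits to the contact
point, so $\mathsf P\circ z_*$ is embedded. For a nearby Jordan curve $z$,
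the map $\mathsf P$ sends the viscous region conformally onto the interior
of $Z=\mathsf P\circ z$. In the one-phase problem, $-V$ is the
Dirichlet--Neumann operator of the viscous region applied to $\kappa$. By
conformal invariance and \eqref{S} below,
\begin{equation}\label{imm}
|z_\alpha|V=-\Lambda\kappa+\mathsf S[Z]\kappa ,
\end{equation}
where $\mathsf S$ is the operator for an interior viscous fluid. The right
side makes sense for all curves near $z_*$, embedded or not. The proof of
Lemma \ref{smooth} applies to it unchanged. This extends the flow
continuously to such curves.

Displace one of the touching arcs normally by
$n^{-5/2}\beta(n(\alpha-\alpha_0))$, where $\alpha_0$ is the contact
parameter, $\beta\in C_c^\infty$, $\beta(0)=\beta'(0)=0$ and
$\Lambda^3\beta(0)\ne0$. As $n\to\infty$, the displacement tends to $0$ in
$C^2$, so the contact stays quadratic. The curves stay bounded in
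$C^{5/2}$, and $\kappa_\alpha$ stays bounded in $L^1$. Thus the last term
of \eqref{imm} is bounded. It follows that
$V(\alpha_0)=-cn^{1/2}\Lambda^3\beta(0)+o(n^{1/2})$ with $c>0$, while $V$
stays bounded on the other arc.

For large $n$ and the right sign of $\beta$, the gap between the arcs has
negative time derivative at the contact. So the arcs cross at small
positive times. Crossing is stable under perturbation. Open the stem by a
$C^\infty$-small amount, and normalize the length. The result is a Jordan
curve whose solution self-intersects in finite time. Both modifications
change $\theta$ arbitrarily little in $H^1$.
\end{proof}

\section{Appendix}
\begin{proof}[Proof of Lemma \ref{smooth}]
Let $Z$ be an embedded curve of class $C^{\beta+2}$ parametrized by $\T$,
where $\beta>0$ is not an integer. The kernel
\[
\frac{Z_\alpha(\alpha)}{Z(\alpha)-Z(\alpha')}
-\frac12\cot\frac{\alpha-\alpha'}2
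\]
is of class $C^\beta$ and depends smoothly on $Z$. So the operator in the
first equation of (B.1) is a compact perturbation of the identity. It is
injective on functions of mean zero: a null vector has $\D(\psi,\psi)=0$,
so $\psi$ is constant on one side, hence on both. Solving (B.1), with an
arbitrary function $k$ in place of $\kappa$, therefore gives
\begin{equation}\label{S}
|Z_\alpha|V=-\Lambda k+\mathsf S[Z]k,\qquad
\|\mathsf S[Z]k\|_{C^\beta}\le C\|k_\alpha\|_{L^1}.
\end{equation}
The operator $\mathsf S[Z]$ is locally Lipschitz in $Z$ and $A$. By
compactness, the constants are uniform when the $C^{\beta+2}$ norm and the
chord-arc constant are bounded.

We use the variables of Hou, Lowengrub and Shelley \cite{HLS}:
$z_\alpha=s_\alpha e^{i\vartheta}$, with $\vartheta=\alpha+\theta$ and
$s_\alpha=L/2\pi$. The equations are
\[
s_\alpha\theta_t=-V_\alpha+\mathsf T\vartheta_\alpha,\qquad
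L_t=\int_\T\vartheta_\alpha V\,d\alpha,\qquad
\mathsf T_\alpha=\frac{L_t}{2\pi}-\vartheta_\alpha V,
\]
with $\mathsf T(0)=0$ and $z_t(0)=V\nu$. If $e^{i\vartheta}$ has nonzero
mean, we subtract the mean when reconstructing the curve. The identity
$\partial_t(s_\alpha e^{i\vartheta})
=\partial_\alpha((\mathsf T-iV)e^{i\vartheta})$ shows that a mean which is
zero initially stays zero.

By \eqref{S}, $\theta_t+s_\alpha^{-3}\Lambda^3\theta$ is a locally
Lipschitz function of $(\theta,L,z(0))$, from $C^{\beta+1}$ to
$C^{\beta-1}$, for $\beta>1$. After the time change
$dt'=s_\alpha^{-3}dt$, the system is semilinear. Its nonlinearity loses
two derivatives, which $e^{-t\Lambda^3}$ regains at the integrable cost
$t^{-2/3}$. The contraction principle with $\beta=3/2$ gives existence,
uniqueness, continuous dependence and the bound on the life span.
Bootstrapping in $\beta$ gives smoothness. Finally,
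$\int V\,ds=\int d\psi=0$ and $L_t=\int\kappa\,d\psi=-\D(\psi,\psi)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{prep}]
Everything is evaluated at $t=0$. Write $\psi=\psi_v$. By \eqref{data},
\begin{equation}\label{conormal}
|\partial_x^jh|\le C_j\omega^{2-j}\ \text{ on }[0,1],\qquad
\sum_{j\le2}\|\omega^j\partial_x^{j}\kappa_x\|_{L^2(0,b)}\le C .
\end{equation}
By (A.1), $\int\mu\nabla\psi\cdot\nabla u=\int_0^b\kappa_xu\,dx$ for every
$u$ that vanishes on the axes. Taking $u=\psi$ and using Lemma
\ref{metric}(a) gives $g(v,v)\le C$.

\emph{A weighted bound.}
Let $\Theta=(\delta+|z|^2)^{-1}$. We claim that
\begin{equation}\label{weight}
\int\mu\,\Theta|\nabla\psi|^2\le C .
\end{equation}
Test with $u=\Theta\psi$. The right side is at most
$C\|\Psi\omega^{-2}\|_{L^2}$. As in Lemma \ref{metric}(a), this is at most
$C(\int\mu\Theta|\nabla\psi|^2)^{1/2}$. It remains to absorb
$\int\mu\psi\nabla\Theta\cdot\nabla\psi$. For a small fixed $c$, the
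region $|z|\ge c$ contributes at most $Cg(v,v)$, by Poincar\'e's
inequality.

On the quarter circle $|z|=r\le c$, let $p(r)$ be the best constant in
$\int\mu\psi^2d\vartheta\le p^2\int\mu\psi_\vartheta^2\,d\vartheta$, where
$\vartheta$ is now the polar angle and $\psi$ vanishes at both ends. Since
$\nabla\Theta$ is radial with modulus $2r\Theta^2$,
\[
\int\mu|\psi\,\nabla\Theta\cdot\nabla\psi|\,d\vartheta
\le p(r)\,r^2\Theta\int\mu\,\Theta|\nabla\psi|^2d\vartheta .
\]
The interface cuts the quarter circle into at most two arcs, and $\psi$
vanishes at one end of each. So $p\le1$ always. For $r\le\delta^{2/3}$ we
have $r^2\Theta\le\delta^{1/3}$. For $\delta^{2/3}\le r\le c$, the interior
arc has angle $\varepsilon\le C(r+\delta/r)$, which is small, and
$\psi(\varepsilon)^2\le\varepsilon\int_0^\varepsilon\psi_\vartheta^2$. As
$\mu_2>0$ is fixed, $p$ is at most the Dirichlet value $1/2$ plus a small
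error. Thus $p\,r^2\Theta\le3/5$ for all $r\le c$, and \eqref{weight}
follows.

\emph{Tangential derivatives.}
For dyadic $\lambda$ between $\sqrt\delta$ and $c$, consider the box where
$\omega(x)$ is comparable to $\lambda$ and $0<y<\lambda$. Reflect in $x=0$
for the innermost box. Replace $y$ by $\lambda^2y/h$ below the interface,
and by $\lambda^2+y-h$ above it. This change of variables is uniformly
bi-Lipschitz and maps the interface to $y=\lambda^2$. By
\eqref{conormal}, the new coefficients are $\mu$ times a uniformly
elliptic matrix whose $j$th derivative in $x$ is $O(\lambda^{-j})$.

For $u$ vanishing on $y=0$, the trace on the interface satisfies
$\|u\|^2_{L^2}\le C\lambda^2\int\mu|\nabla u|^2$. Differentiate the
equation once and then twice in $x$, and apply Caccioppoli's inequality
each time. On a slightly smaller box this gives
\[
\lambda^4\int\mu|\nabla\partial_x^2\psi|^2
\le C\int_{\rm box}\mu|\nabla\psi|^2
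+C\lambda^2\sum_{j\le2}
\|\lambda^j\partial_x^j\kappa_x\|_{L^2({\rm box})}^2 .
\]
By the trace bound, on the corresponding interval,
\[
\|\Psi_{xx}\|_{L^2}^2\le C\int_{\rm box}\mu\,\Theta|\nabla\psi|^2
+C\sum_{j\le2}\|\omega^j\partial_x^j\kappa_x\|_{L^2({\rm box})}^2 .
\]
Away from the neck, the same argument applies at unit scale in the chart
$P$. Summing, and using \eqref{conormal} and \eqref{weight}, we get
$\|v\|_{H^1}\le C_0$.

\emph{The limit.}
The bounds on $\Psi_{xx}$ and $\Psi\omega^{-2}$ in $L^2$ show that
$\bar\Psi=\ell^{-3/2}\Psi(\ell\,\cdot)$ is bounded in
$H^2_{loc}[0,\infty)$. Take $\varphi=\bar\Phi'(x/\ell)$ in (C.1), with
$\bar\Phi\in C_c^\infty(0,\infty)$. By Lemma \ref{metric}(c) and
\eqref{weight},
\[
g(v,\varphi)=\ell^{3/2}\mu_2\int\frac{\bar\Psi\bar\Phi}{\bar h}\,dx
+O(\ell^2),\qquad
E'(w_0)\varphi=\ell^{3/2}\int U_0''\bar\Phi''\,dx+O(\ell^3),
\]
where $\bar h=\ell^{-2}h(\ell\,\cdot)\to x^2$. So every limit point of
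$\bar\Psi$ equals $-\mu_2^{-1}x^2U_0''''=-\mathsf AU_0$.
\end{proof}

\end{document}
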